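# Convex Hamiltonians in one degree of freedom have simple spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every eigenvalue of $T(D)+V(x)$ on $L^2(\mathbb R)$ is simple when $T$ and $V$ are convex, confining and of regular (at most exponential) growth. The same holds for confining sums of convex functions of linear combinations of $x$ and $D$, and for Toeplitz operators on Fock space with convex symbols. This covers relativistic and fractional Schrödinger operators of order at least one, higher-order anharmonic oscillators, and quantized mirror curves. Under uniform convexity, every spectral gap is at least that of the comparison harmonic oscillator. We also prove an oscillation theorem. As an application, we prove the eigenvalue conjecture of Mityagin and Sobolev and address their two other questions.

## 1. Introduction

Put $D=-i\,d/dx$. Mityagin and Sobolev [MS] studied the operator $K_\beta$ on $L^2(\mathbb R)$ with kernel
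$$K_\beta(x,y)=\frac1\pi\,\frac1{1+(x-y)^2+\beta^2\Theta(x,y)} .$$
They showed that, as $\beta\to0$, its top eigenvalue is governed by the ground state of $A=|D|+\frac12\Theta(x,x)$. Their proof uses Perron–Frobenius positivity, which does not reach the excited states.

Their questions about those states lead to a basic problem. How much of Sturm's theory survives when $D^2$ is replaced by a nonlocal or higher-order operator? There is then no Wronskian argument, and in general no maximum principle.

### Previous results

The best results I know are the following.

* For $|D|^\alpha+V$ with $0<\alpha<2$ and $V$ even and nondecreasing in $|x|$, Frank, Lenzmann and Silvestre [FLS] proved simplicity within the even sector. This does not exclude coincidences of even and odd levels, and it does not treat asymmetric potentials.
* Lőrinczi and Małecki [LM] solved $|D|+x^2$ explicitly and obtained simplicity. Durugo and Lőrinczi [DL] treated $|D|+x^4$ by special functions.
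* On an interval with $V=0$, simplicity is due to Kwaśnicki [K] for $1\le\alpha<2$ and to Fall, Ghimenti, Micheletti and Pistoia [FGMP] for $0<\alpha<2$. Kwaśnicki and Wszoła [KW] extended it to a large class of complete Bernstein functions of $D^2$.
* The $n$-th eigenfunction of a fractional Schrödinger operator changes sign at most $2(n-1)$ times. This is due to Frank and Lenzmann [FL] for $n=2$, and to Hur, Johnson and Martin [HJM] in general.
* For mirror-curve operators of Grassi, Hatsuda and Mariño [GHM], such as $e^{x}+e^{\hbar D}+e^{-x-\hbar D}$, discreteness of the spectrum and a Weyl law are known [KMZ, LST]. I know of no proof of simplicity. For $2\cosh D+V$ with nonconvex $V$, Grassi and Mariño [GM] found degenerate levels.

### Results

For a nonzero linear form $\ell(x,\xi)=ax+b\xi$, put $L=ax+bD$. For $z=(x,\xi)$ let
$$\mathcal Bu(z)=(2\pi)^{-1/2}\pi^{-1/4}\int e^{-i\xi y-(y-x)^2/2}u(y)\,dy,\qquad G_\sigma(z)=\frac{e^{-|z|^2/\sigma}}{\pi\sigma}.$$
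The anti-Wick operator $g^A=\mathcal B^*g\,\mathcal B$ is the Toeplitz operator on Fock space with symbol $g$. Its Weyl symbol is $g*G_1$. We write $h^w$ for the Weyl quantization of $h$; see [F].

Call $f:\mathbb R^d\to[0,\infty)$ *admissible* if it is convex and $|\nabla f|\le\kappa(1+f)$ a.e. for some $\kappa$. Examples are $|t|^\alpha$ and $t_\pm^\alpha$ for $\alpha\ge1$, $\sqrt{t^2+m^2}$, $e^{ct}$, and their sums and translates.

A *convex Hamiltonian* is a finite form sum
$$H=\sum_j f_j(L_j)+g^A,\qquad\text{with Weyl symbol}\quad h=\sum_j f_j\circ\ell_j+g*G_1,\tag{1}$$
where the $f_j$ and $g$ are admissible. It is *confining* if $h(z)\to\infty$ as $|z|\to\infty$. Eigenvalues $\lambda_1\le\lambda_2\le\cdots$ are counted with multiplicity.

**Theorem 1 (simplicity).**

(a) *Every confining convex Hamiltonian has discrete, simple spectrum.*

(b) *Let $T(\xi)=|\xi|^\alpha$ with $1\le\alpha\le2$, or $T(\xi)=\sqrt{\xi^2+m^2}$. Let $V:\mathbb R\to[0,\infty]$ be any lower semicontinuous convex function that is finite on some open interval and tends to $\infty$ at $\pm\infty$. Then $T(D)+V$ has discrete, simple spectrum.*

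Part (a) includes $|D|^\alpha+|x|^\gamma$ for all $\alpha,\gamma\ge1$. It includes every Toeplitz operator with an admissible confining symbol. For every $\hbar>0$, it includes all mirror-curve operators $\sum c_je^{a_jx+b_j\hbar D}$ with $c_j>0$ whose Newton polygon contains the origin in its interior. Part (b) allows Dirichlet conditions outside an interval.

**Theorem 2 (sharp bound for all gaps).** *Let $q(z)=\frac12z\cdot Qz$ with $Q$ symmetric and positive definite. Let $H=q^w+H_0$, where $H_0$ has the form (1) with arbitrary nonnegative convex $f_j$ and $g$. Assume that the form sum is densely defined. Then*
$$\lambda_{n+1}-\lambda_n\ge\sqrt{\det Q}\qquad\text{for every }n\ge1 .$$

Equality holds for all $n$ when $H_0=0$. After a translation in phase space, the theorem gives
$$\lambda_{n+1}-\lambda_n\ge\sqrt{\inf T''\cdot\inf V''}\qquad\text{for }T(D)+V(x).$$
It also applies to $g^A$ whenever $\nabla^2g\ge Q$. For ordinary Schrödinger operators and $n=1$, the bound goes back to Brascamp and Lieb [BL].

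**Theorem 3 (oscillation).** *Let $T,V$ be admissible and tend to $\infty$ at $\pm\infty$. Let $u_n$ be the $n$-th eigenfunction of $T(D)+V(x)$. Then $u_n\in C^1$, and*
$$\Phi_n(x,\xi)=u_n'(x)-i\xi u_n(x)$$
*has no zero on the energy curve $\Gamma_n=\{T(\xi)+V(x)=\lambda_n\}$. Its winding number along $\Gamma_n$, traversed counterclockwise, is exactly $n$.*

*Suppose also that $T$ is even and $T(\xi)>T(0)$ for $\xi\ne0$. Then all zeros of $u_n$ in the classically allowed interval $\{V+T(0)<\lambda_n\}$ are simple, and their number is $n-1$, $n$ or $n+1$. If $V$ is even too, then $u_n(-x)=(-1)^{n-1}u_n(x)$.*

**Theorem 4 (the questions of [MS, §6]).** *Let $\Theta$ be measurable, symmetric and homogeneous of degree $\gamma>0$. Assume that it lies between two positive constants on the unit circle and is continuous at $\pm(1,1)$. Let $\mu_1(\beta)\ge\mu_2(\beta)\ge\cdots$ be the positive eigenvalues of $K_\beta$.*

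(a) *For every $j$, $\ \beta^{-2/(\gamma+1)}(1-\mu_j(\beta))\to\lambda_j(A)$ as $\beta\to0$.*

(b) *Let $\gamma\ge1$ and fix $J$. For small $\beta$ the top $2J$ eigenvalues are simple. If $\Theta(-x,-y)=\Theta(x,y)$, the even and odd eigenvalues interlace strictly:*
$$\mu_1^{\rm e}>\mu_1^{\rm o}>\mu_2^{\rm e}>\dots>\mu_J^{\rm e}>\mu_J^{\rm o}.$$

(c) *For the superconductivity model $\Theta=(x^2+y^2)^2$, the operator $K_\beta$ has a negative eigenvalue if and only if $\beta>1$.*

**The idea.** Let a convex energy curve pass through the origin. Seen from the origin, a point moving along the curve turns monotonically, so the slope $\xi/x$ is monotone along the classical flow. Lemma 5 is an exact quantum version of this fact, with multiplier $x^{-1}D$. It belongs to the tradition of virial and Pohozaev identities, used for related purposes in [FLS, FGMP]. The multiplier requires only one linear condition, $u'(0)=0$, and this can be met in any two-dimensional space.

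**Conventions.** We write $\langle u,v\rangle=\int u\bar v$ and $N=x^2+D^2$. The Sobolev spaces are $W^s$ and the Schwartz space is $\mathcal S$.

The unitary map $u\mapsto e^{-i\xi_0\,\cdot}u(x_0+\cdot)$ replaces $h$ by $h(z_0+\cdot)$ and preserves the class (1). The derivative of the new function at $0$ is $u'(x_0)-i\xi_0u(x_0)$. We call this *moving $z_0$ to the origin*.

## 2. The identity

Let $h$ be real and smooth, with polynomially bounded derivatives. For $u_1,u_2\in\mathcal S$ put
$$\mathcal M_s^h[u_1,u_2]=\sum_{i,j=1}^2\big\langle\,[(\partial_i\partial_jh)(s\,\cdot)]^w\,u_i,\,u_j\big\rangle .$$
Since $(f\circ\ell)^w=f(L)$, we have
$$\mathcal M^{f\circ\ell}_s[u_1,u_2]=\langle f''(sL)w,w\rangle,\qquad w=au_1+bu_2.\tag2$$

**Lemma 5.** *If $u,v\in\mathcal S$ and $Du=xv$, then*
$$2\operatorname{Im}\langle v,(h^w-h(0))u\rangle=\int_0^1s\,\mathcal M_s^h[u,v]\,ds.\tag3$$
*Also, for every $u\in\mathcal S$,*
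$$\big\langle\big(h^w-h(0)-\nabla h(0)\cdot(x,D)\big)u,u\big\rangle=\int_0^1(1-s)\,\mathcal M_s^h[xu,Du]\,ds.\tag4$$

*Proof.* First let $h=f\circ\ell$. Then (4) is Taylor's formula for $f$. For (3), write $f(t)=f(0)+t\phi(t)$, so that $\phi'(t)=\int_0^1sf''(st)\,ds$. Put $w=au+bv$. Then $Lu=xw$, and (3) reads
$$2\operatorname{Im}\langle v,L\phi(L)u\rangle=\langle\phi'(L)w,w\rangle.\tag5$$
Suppose $b\ne0$. The number $\langle u,L\phi(L)u\rangle$ is real, and $[x,\phi(L)]=ib\,\phi'(L)$. Hence
$$2b\operatorname{Im}\langle v,L\phi(L)u\rangle=2\operatorname{Im}\langle w,\phi(L)xw\rangle=\tfrac1i\langle[x,\phi(L)]w,w\rangle=b\langle\phi'(L)w,w\rangle .$$
If $b=0$, the left side of (5) is
$$2a\operatorname{Im}\langle Du,\phi(ax)u\rangle=-a\int\phi(ax)(|u|^2)'\,dx=a^2\int\phi'(ax)|u|^2dx .$$
This proves (5).

Both identities are linear in $h$. A real $h\in C_c^\infty$ is a superposition of functions $\cos(\ell+c)$, so they hold for such $h$. Matrix elements of Weyl operators between Schwartz functions are integrals of the symbol against Schwartz (Wigner) functions. Cutting off $h$ and using dominated convergence gives the general case. ∎

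Call a convex Hamiltonian *regular* if $H=q^w+B$, where:

* $q(z)=\frac12(z-z_*)\cdot Q(z-z_*)$ with $Q>0$;
* $B$ has the form (1), with $g$ Lipschitz and each $f_j$ smooth with bounded derivatives of all orders $\ge1$.

Put $\Sigma^m=\operatorname{Dom}N^{m/2}$. All derivatives of order $\ge1$ of the symbol of $B$ are bounded. So $B:\Sigma^{m+1}\to\Sigma^m$ for integers $m\ge0$, by the Calderón–Vaillancourt theorem. Thus $H$ is self-adjoint on $\Sigma^2$ and has compact resolvent. Iterating $q^wu=(\lambda-B)u$ shows that its eigenfunctions lie in $\mathcal S$.

For $0<s<1$, **every term of a regular $H$ contributes nonnegatively to $\mathcal M_s^h$**. For $f_j(L_j)$ this is (2). For $g^A$ put $S_s=\nabla^2(g*G_{1-s^2})$, a positive semidefinite matrix function. Then
$$\nabla^2(g*G_1)(sz)=(S_s*G_{s^2})(sz)=\big(S_s(s\,\cdot)*G_1\big)(z).$$
Therefore, with $\mathbf u=(u_1,u_2)$,
$$\mathcal M_s^{g*G_1}[\mathbf u]=\int S_s(sz)\,\mathcal B\mathbf u(z)\cdot\overline{\mathcal B\mathbf u(z)}\,dz\ge0.\tag6$$
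In particular,
$$\mathcal M^h_s[\mathbf u]\ge\int Q\mathbf u\cdot\bar{\mathbf u}\,dx.\tag7$$

**Proposition 6.** *Let $H$ be regular. Then:*

1. *$\lambda_1>\min h$.*
2. *If $Hu=\lambda u$, $u\neq0$ and $h(x_0,\xi_0)=\lambda$, then $u'(x_0)\ne i\xi_0u(x_0)$.*
3. *$\lambda_{n+1}-\lambda_n\ge\omega:=\sqrt{\det Q}$ for all $n$.*

*Proof.* For (1), move the minimum point of $h$ to the origin and use (4) and (7).

For (2), move $(x_0,\xi_0)$ to the origin. If $u'(0)=0$, then $v=Du/x\in\mathcal S$. The left side of (3) vanishes while the right side is positive, a contradiction.

For (3), put $E=(\lambda_n+\lambda_{n+1})/2$ and $d=(\lambda_{n+1}-\lambda_n)/2$. By (1), $h$ takes the value $E$, so we may assume $h(0)=E$. Choose $u\ne0$ in the span of the $n$-th and $(n+1)$-th orthonormal eigenfunctions with $u'(0)=0$. Then $\|(H-E)u\|=d\|u\|$.

Put $v=Du/x$ and $v_*=v+(Q_{12}/Q_{22})u$. Since $\langle u,(H-E)u\rangle$ is real, (3) and (7) give
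$$\frac12\Big(Q_{22}\|v_*\|^2+\frac{\omega^2}{Q_{22}}\|u\|^2\Big)\le2\operatorname{Im}\langle v_*,(H-E)u\rangle\le2d\,\|u\|\,\|v_*\| .$$
The left side is positive, so $v_*\neq0$. It is also at least $\omega\|u\|\|v_*\|$. Hence $2d\ge\omega$. ∎

## 3. Approximation and proof of Theorem 2

We use monotone convergence of closed nonnegative forms [Si]. An increasing sequence converges to its supremum in the strong resolvent sense, with resolvents extended by zero off the closure of the form domain. A decreasing sequence with closable limit converges to the closure of that limit. If the resolvents are dominated by one compact operator, they converge in norm, and so the eigenvalues converge.

For convex $f\ge0$ put
$$f^{[k]}(z)=\min_w\big(f(w)+k|z-w|\big).$$
These functions are nonnegative, convex and $k$-Lipschitz, and they increase to $f$. If $w$ is a minimizer and $f^{[k]}$ is differentiable at $z$, then $\nabla f^{[k]}(z)\in\partial f(w)$ and $f(w)\le f^{[k]}(z)$. So admissibility is preserved with the same $\kappa$. Mollifying at scale $k^{-2}$ also preserves it, and changes $f^{[k]}$ by $O(1/k)$ uniformly.

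**Proof of Theorem 2.** Replace $f_j,g$ by $f_j^{[k]},g^{[k]}$. The resulting forms increase to that of $H$ and dominate $q^w$, so their eigenvalues converge to those of $H$. Mollifying the $f_j^{[k]}$ changes the eigenvalues by $O(1/k)$ and gives regular Hamiltonians with the same $Q$. Apply Proposition 6(3). ∎

Simplicity without uniform convexity does not pass to limits so easily. We need uniform estimates.

**Lemma 7.** *A confining convex Hamiltonian $H$ has compact resolvent. There are regular Hamiltonians*
$$H_k=\varepsilon_kN+\sum_jf_{j,k}(L_j)+g_k^A,\qquad\varepsilon_k\to0,$$
*converging to $H$ in the norm resolvent sense. The functions $f_{j,k},g_k$ are admissible with a common constant. They and the symbols $h_k$ converge locally uniformly to $f_j,g,h$. Moreover, uniformly in $k$,*
$$H_k\ge c(|x|+|D|)-C,\qquad c>0.\tag8$$

*Proof.* Build $H^{[k]}$ and $h^{[k]}$ from $f_j^{[k]}$ and $g^{[k]}$. Then $h^{[k]}\uparrow h$ locally uniformly. For some $k_0$ we have $h^{[k_0]}>h^{[k_0]}(0)+1$ on a large circle. Convexity gives $h^{[k_0]}\ge c(|x|+|\xi|)-C$.

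Gaussian smoothing changes a Lipschitz function by a bounded function. Thus $H^{[k]}-(h^{[k]})^A$ and $(|x|+|\xi|)^A-(|x|+|D|)$ are bounded operators. It follows that $H^{[k_0]}$ satisfies (8), and hence so do $H$ and all $H^{[k]}$ with $k\ge k_0$. Their resolvents are compact, and $H^{[k]}\to H$ in the norm resolvent sense.

For fixed $k\ge k_0$, the form domain of $H^{[k]}$ is that of $|x|+|D|$, in which $\mathcal S$ is dense. Hence $H^{[k]}+\varepsilon N\to H^{[k]}$ in the norm resolvent sense as $\varepsilon\downarrow0$. Choose $\varepsilon_k$ small enough and mollify the $f_j^{[k]}$. ∎

**Lemma 8.** *Normalized eigenfunctions of the $H_k$ with eigenvalues in a fixed bounded set are bounded in $W^{7/4}$, uniformly in $k$.*

*Proof.* Drop the index $k$ and put $\|w\|_*^2=\langle(H+1)w,w\rangle$. By (8), $\|w\|_{W^{1/2}}\le C\|w\|_*$. For $0<y\le1$ let
$$\tau_yw=w(\cdot+y),\quad\Delta=\tau_y-1,\quad H(y)=\tau_yH\tau_{-y},\quad\dot H(y)=\tfrac{d}{dy}H(y).$$
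The operator $H(y)$ is built from translates of the same convex functions. Admissibility gives, on $\mathcal S$ and with uniform constants,
$$\|\tau_{\pm y}w\|_*\le C\|w\|_*,\qquad|\langle\dot H(y)w_1,w_2\rangle|\le C\|w_1\|_*\|w_2\|_* .$$
Convexity gives $P:=\dot H(y)-\dot H(0)\ge0$. Plancherel's theorem gives $\|\Delta w\|^2\le Cy\|w\|_*\|\Delta w\|_*$.

If $(H-\lambda)w=F$, then $(H-\lambda)\Delta w=\Delta F-(H(y)-H)\tau_yw$. Pairing with $\Delta w$ yields
$$\|\Delta w\|_*^2\le|\langle\Delta F,\Delta w\rangle|+Cy\|w\|_*\|\Delta w\|_*.\tag9$$
For a normalized eigenfunction $u$, take $w=u$ and $F=0$. Then $\|\Delta u\|_*\le Cy$, and so $\|u'\|_*\le C$.

Next take $w=u'$ and $F=-\dot H(0)u$. Then $\Delta F=-\dot H(y)\Delta u-Pu$, and
$$\langle Pu,u\rangle=\langle\dot H(0)\tau_{-y}u,\tau_{-y}u\rangle-\langle\dot H(0)u,u\rangle\le Cy .$$
The Cauchy–Schwarz inequality for $P$ gives $|\langle\Delta F,\Delta w\rangle|\le Cy^{1/2}\|\Delta w\|_*$. By (9), $\|\Delta u'\|^2_{W^{1/2}}\le Cy$.

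Multiply by $y^{-3/2}$ and integrate over $(0,1)$. Since $\int_0^1|e^{iy\xi}-1|^2y^{-3/2}dy\ge c|\xi|^{1/2}$ for $|\xi|\ge1$, this bounds $u'$ in $W^{3/4}$. ∎

Let $Hu=\lambda u$, and let $\Pi_k$ be the spectral projection of $H_k$ for a small interval about $\lambda$. These projections have bounded rank, and $\Pi_ku\to u$ in $L^2$. Lemma 8 and interpolation give
$$\Pi_ku\to u\ \text{ in }W^{5/3}\subset C^1,\qquad(H_k-\lambda)\Pi_ku\to0\ \text{ in }W^1.\tag{10}$$
The class (1) is invariant under the Fourier transform, so also $xu\in L^2$.

*Remark.* Our form sums agree with the Friedrichs extensions used in [LST]. Indeed, let $\mathscr D\neq0$ be a subspace of the form domain $\mathcal Q$ that is invariant under the Weyl translations $\tau_z$. Then $\mathscr D$ is dense in $L^2$. The $\tau_z$ are strongly continuous on $\mathcal Q$, with norm $O(e^{C|z|})$. So $\int G_\sigma(z)\tau_z\,dz$ maps $\mathscr D$ into its $\mathcal Q$-closure and tends strongly to $1$ on $\mathcal Q$ as $\sigma\to0$. For small $\sigma$ this operator is a multiple of some $e^{-tN}$, hence bounded from $L^2$ to $\mathcal Q$. Thus $\mathscr D$ is a form core.

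## 4. Proof of Theorem 1

### Preparations

If $g$ is constant in some direction, then $g^A$ has the form $f(L)$, and we absorb it into the sum. Otherwise $S_s=\nabla^2(g*G_{1-s^2})$ is positive definite everywhere. Indeed, $e\cdot S_s(z)e=0$ forces the nonnegative measure $\partial_e^2g$ to vanish, and $g\geq0$ is then constant in the direction $e$.

So we assume that either $g=0$ or $S_s>0$. We combine terms with proportional $\ell_j$ and discard constant $f_j$. No remaining $f_j$ is affine. If $g=0$, confinement requires at least two terms.

Call $t_0$ a *vertex* of $f_j$ if $f_j$ is affine on both $(-\infty,t_0]$ and $[t_0,\infty)$. Each $f_j$ has at most one vertex.

The operator $L=ax+bD$ becomes multiplication by $t$ under the unitary map
$$Uu(t)=(2\pi|b|)^{-1/2}\int e^{i(ax^2/2-tx)/b}u(x)\,dx\qquad(b\ne0),$$
or under $Uu(t)=|a|^{-1/2}u(t/a)$ if $b=0$. The map $U$ is continuous on $\mathcal S'$. It turns $x$ into the local operator $ib\,\partial_t$, respectively $t/a$. Write $U_j$ for the map belonging to $L_j$.

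For $i\ne j$, the map $U_iU_j^{-1}$ is a Fourier transform, up to a dilation and unimodular multipliers on both sides. By the F. and M. Riesz theorem, a nonzero $L^2$ function whose Fourier transform vanishes on a half-line is nonzero almost everywhere. Hence, for $u\in L^2$:
$$\text{if } i\neq j\text{ and }U_iu,\ U_ju\text{ each vanish on a half-line, then }u=0.\tag{11}$$

### Passing to the limit in the identity

**Lemma 9.** *Let $u_k,v_k\in\mathcal S$ satisfy $Du_k=xv_k$ and $u_k\to u$ in $L^2$. Suppose that, for some constants $c_k$, the sequence $v_k-c_k\delta_0$ is bounded in $W^{-1}$ and*
$$\langle v_k,(H_k-h_k(0))u_k\rangle=o(1+|c_k|).\tag{12}$$
*If $g\ne0$, then $u=0$. If $g=0$, then $U_ju$ vanishes on a half-line whenever $0$ is not a vertex of $f_j$.*

*Proof.* After passing to a subsequence, one of two cases occurs.

* (I) $|c_k|\to\infty$. Put $(\tilde u_k,\tilde v_k)=(u_k,v_k)/c_k$, which tends to $(0,\delta_0)$.
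* (II) $c_k$ is bounded. Put $(\tilde u_k,\tilde v_k)=(u_k,v_k)$, which tends to some $(u,v)$.

In both cases the first component converges in $L^2$ and the second weakly in $W^{-1}$. By (3) and (12),
$$\int_0^1s\,\mathcal M_s^{h_k}[\tilde u_k,\tilde v_k]\,ds\to0 .$$
The terms of $H_k$ contribute nonnegatively, so each contribution tends to zero.

Suppose $g\ne0$. The matrices $S_s$ of $g_k$ converge pointwise to that of $g$, and $\mathcal B\tilde u_k,\mathcal B\tilde v_k$ converge pointwise. By (6), Fatou's lemma and $S_s>0$, the limit pair is zero. This excludes (I) and gives $u=0$.

Suppose $g=0$. Fix $j$, and put $w_k=a_j\tilde u_k+b_j\tilde v_k$ and $\phi_k(t)=(f_{j,k}(t)-f_{j,k}(0))/t$. Then $xw_k=L_j\tilde u_k$, and by (2),
$$\phi_k'\ge0,\qquad\int\phi_k'\,|U_jw_k|^2dt\to0.\tag{13}$$

In case (I), choose $j$ with $b_j\ne0$. Then $U_jw_k$ tends in $\mathcal S'$ to the nonzero constant $b_jU_j\delta_0$. Its derivative $(ib_j)^{-1}t\,U_j\tilde u_k$ tends to zero in $L^2_{\rm loc}$, so the convergence is locally uniform. But for large $R$,
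$$\int_{-R}^R\phi_k'\,dt\to\frac{f_j(R)+f_j(-R)-2f_j(0)}R>0 .$$
This contradicts (13). So case (II) holds.

Suppose $0$ is not a vertex of $f_j$. Then $f_j$ has a point of differentiability $t_0\ne0$ with $t_0f_j'(t_0)-f_j(t_0)+f_j(0)>0$. The function
$$t^2\phi_k'(t)=tf_{j,k}'(t)-f_{j,k}(t)+f_{j,k}(0)$$
is nondecreasing in $|t|$ on each half-axis. At $t_0$ it converges to this positive number. So for large $k$ we have $\phi_k'\ge c/t^2$ on the open half-line $I$ beyond $t_0$.

By (13), $U_jw=0$ on $I$, where $w=a_ju+b_jv$. Since $U_jxU_j^{-1}$ is local, $t\,U_ju=U_j(xw)=0$ on $I$. ∎

**Lemma 10.** *If $Hu=\lambda u$, $h(0)=\lambda$ and $u'(0)=0$, then the conclusions of Lemma 9 hold for $u$.*

*Proof.* Let $\chi(x)=xe^{-x^2/2}$. By (10), $\eta_k=(\Pi_ku)'(0)\to0$. Put
$$u_k=\Pi_ku-\eta_k\chi,\qquad v_k=Du_k/x\in\mathcal S .$$
The functions defining $H_k$, and their gradients, are bounded by $Ce^{\kappa|\cdot|}$. The images of $\chi$ and $\chi'$ under $U_j$ and $\mathcal B$ have Gaussian decay. Since $(H_k\chi)'=H_k\chi'+\dot H_k(0)\chi$, the sequence $H_k\chi$ is bounded in $W^1$. With (10) and $h_k(0)\to\lambda$, this gives
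$$(H_k-h_k(0))u_k\to0\quad\text{in }W^1 .$$
Next, $i\hat v_k'=\xi\hat u_k$. Hardy's inequality gives
$$\big\|(\hat v_k-\hat v_k(0))/\xi\big\|\le2\|Du_k\|\le C .$$
So $v_k-c_k\delta_0$ is bounded in $W^{-1}$ for $c_k=\sqrt{2\pi}\,\hat v_k(0)$, and (12) follows. ∎

### Proof of (a)

Proposition 6(1) gives $\lambda_1\ge\min h$ in the limit.

If $g=0$, this inequality is strict. To see this, move a minimum point of $h$ to the origin. There are $s_j\in\partial f_j(0)$ with $\sum s_j\ell_j=0$. For an eigenfunction $u$,
$$\langle(H-\min h)u,u\rangle=\sum_j\int\big(f_j(t)-f_j(0)-s_jt\big)|U_ju|^2dt .$$
Each weight is nonnegative, and positive on a half-line. By (11) the sum is positive.

Now let $\lambda$ be a multiple eigenvalue, and choose $z_0$ with $h(z_0)=\lambda$. If $g=0$, require also that $\ell_j(z_0)$ is not a vertex of $f_j$ for $j=1,2$. This is possible because $\{h=\lambda\}$ bounds a compact convex set with nonempty interior, and so is not contained in two lines.

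Move $z_0$ to the origin. The eigenspace contains some $u\ne0$ with $u'(0)=0$. Lemma 10 and (11) give $u=0$, a contradiction. ∎

### Proof of (b)

The spectrum is discrete, since $T(D)+V\ge c(|D|+|x|)-C$. Suppose $\lambda_n=\lambda_{n+1}=\lambda$. Clearly $\lambda>T(0)+\min V$. Choose $x_0$ in the interior $\Omega$ of $\{V<\infty\}$, not a vertex of $V$, and $\xi_0>0$, with $T(\xi_0)+V(x_0)=\lambda$. Move $(x_0,\xi_0)$ to the origin.

The construction in Lemma 7 still gives regular $H_k=T_k(D)+V_k$ satisfying (8), with convergent eigenvalues. Here $T_k$ and $V_k$ include the quadratic terms, and $V_k\to V$ locally uniformly in $\Omega$. We replace Lemma 8 by a local estimate.

The bound $|T'|\le C(1+T)^{1/2}$ passes to $T_k$ in the same way as admissibility, using Jensen's inequality for the mollification. Hence
$$|T_k(\xi)-T_k(\eta)|\le C(1+|\xi-\eta|)^2(1+T_k(\eta))^{1/2}.$$
For $\zeta\in C_c^\infty(\Omega)$, Young's inequality then gives
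$$\|[T_k(D),\zeta]\varphi\|\le C_\zeta\|(1+T_k(D))^{1/2}\varphi\| .$$
Let $\varphi$ be a normalized eigenfunction of $H_k$ with bounded eigenvalue $\lambda'$. Then
$$T_k(D)(\zeta\varphi)=\zeta(\lambda'-V_k)\varphi+[T_k(D),\zeta]\varphi$$
is bounded in $L^2$. Since $T_k\ge c|\xi|-C$, the function $\zeta\varphi$ is bounded in $W^1$.

Take a unit vector $u_k$ with $u_k'(0)=0$ in the span of the $n$-th and $(n+1)$-th eigenfunctions of $H_k$. By (8), a subsequence converges in $L^2$ to a unit vector $u$ in the form domain of $T(D)+V$. Moreover, $(H_k-h_k(0))u_k\to0$ in $W^{1/2}$ and in $W^1_{\rm loc}(\Omega)$.

With $\zeta=1$ near $0$, write
$$v_k=\frac{D(\zeta u_k)}x+\frac{D((1-\zeta)u_k)}x .$$
The first term is supported in $\operatorname{supp}\zeta$. By Hardy's inequality it equals $c_k\delta_0+O(1)$ in $W^{-1}$. The second term is bounded in $W^{-1/2}$. So (12) holds.

The proof of Lemma 9 for $g=0$ uses no growth condition, and applies to each finite-valued term. It shows that $\hat u$ vanishes on a half-line, and that $u$ does too if $V$ is finite. If $V$ takes the value $\infty$, then $u$ vanishes on a half-line automatically. This contradicts (11). ∎

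## 5. Proof of Theorem 3

**No zeros on $\Gamma_n$.** Suppose $\Phi_n$ vanishes at a point of $\Gamma_n$. Move that point to the origin and call the eigenfunction $u$. If $0$ is a vertex of neither $T$ nor $V$, Lemma 10 and (11) give $u=0$.

It cannot be a vertex of both. Otherwise $h-h(0)$ would be positively homogeneous and confining, so $\lambda_n=h(0)=\min h$. This was excluded in Section 4.

Suppose it is a vertex of $T$ only, so $T(\xi)=T(0)+c_1\xi+c_2|\xi|$ with $c_2>0$. By Lemma 10, $u$ vanishes on an open half-line $I$. The eigenvalue equation gives $|D|u=0$ on $I$. The $L^2$ functions $(|D|\pm D)u$ therefore vanish on $I$, and their Fourier transforms vanish on half-lines. Both are zero, so $u=0$. The remaining case follows by Fourier transformation.

**Zeros and phase.** Assume for now that $T$ is even with a strict minimum at $0$. Take $u=u_n$ real, and let $(x_-,x_+)$ be the allowed interval. The lower half of $\Gamma_n$ is a graph $\xi=-p(x)$, where $p$ is continuous, positive inside the interval and zero at $x_\pm$.

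Normalize $u'(x_-)>0$. Let $\vartheta$ be the continuous argument of $u'+ipu$ with $\vartheta(x_-)=0$. Since $\Phi_n(x,-\xi)=\overline{\Phi_n(x,\xi)}$, the winding number of $\Phi_n$ is $\vartheta(x_+)/\pi$.

The zeros of $u$ in $(x_-,x_+)$ are simple, because $\Phi_n\neq0$. They are exactly the points where $\vartheta\in\pi\mathbb Z$. At each of them $\tan\vartheta=pu/u'$ changes sign from negative to positive, so $\vartheta$ crosses the level upwards.

For $H=N$, the $n$-th Hermite function has $n-1$ zeros, all in $(x_-,x_+)$. It satisfies $uu'>0$ at $x_-$ and $uu'<0$ at $x_+$. So its winding number is $n$.

**The winding number in general.** Consider the regular Hamiltonians $(1-t)N+tH_k$, $0\le t\le1$. They have the common domain $\Sigma^2\subset C^1$ and simple spectrum. So the $n$-th eigenvalue and a suitably chosen eigenfunction depend continuously on $t$, the latter in $C^1$.

By Proposition 6(1), the energy curves bound convex sets with nonempty interior, and they vary continuously. By Proposition 6(2), $\Phi_n$ does not vanish on them. The winding number is therefore constant in $t$, and equals $n$ for $H_k$.

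As $k\to\infty$, the eigenfunctions converge in $C^1$ by (10). Since $\lambda_n>\min h$, the curves converge uniformly to $\Gamma_n$ when parametrized radially about a minimum point of $h$. The limit $\Phi_n$ has no zero on $\Gamma_n$, so its winding number is $n$.

**Consequences.** For even $T$ as above, we now have $\vartheta(x_+)=n\pi$. All crossings of $\pi\mathbb Z$ in $(x_-,x_+)$ are upward. Hence each of $\pi,\dots,(n-1)\pi$ is attained exactly once there. Each of $0$ and $n\pi$ is attained at most once, and no other multiple of $\pi$ is attained. This gives the count of zeros.

If $V$ is even, $u_n$ is even or odd by simplicity. The sign of $u_n'(x_+)/u_n'(x_-)$ is $(-1)^n$, so $u_n$ is even exactly when $n$ is odd. ∎

## 6. Proof of Theorem 4

Part (a) follows the compactness scheme of Widom [W], also used in [MS] and, for kernels of product type, by Sobolev [So]. Here a Dirichlet-form decomposition replaces positivity of the eigenfunction.

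**(a)** Put $\varepsilon=\beta^{2/(\gamma+1)}$. As in [MS], scaling turns the compact operator $K_\beta$ into the operator $B_\varepsilon$ with kernel
$$b_\varepsilon(x,y)=\frac{\varepsilon}{\pi\big(\varepsilon^2+(x-y)^2+\varepsilon^3\Theta(x,y)\big)} .$$
By symmetry of the kernel,
$$\mathcal E_\varepsilon[u]:=\frac{\langle(1-B_\varepsilon)u,u\rangle}\varepsilon=\frac1{2\varepsilon}\iint b_\varepsilon\,|u(x)-u(y)|^2dx\,dy+\int R_\varepsilon|u|^2dx,$$
where
$$R_\varepsilon(x)=\frac1\pi\int\frac{\Theta(x,x+\varepsilon t)\,dt}{(1+t^2)\big(1+t^2+\varepsilon\Theta(x,x+\varepsilon t)\big)} .$$
The region $|t|>r/\varepsilon$ contributes at most $2/(\pi r)$ to $R_\varepsilon$. On its complement $\Theta$ is bounded, locally uniformly in $x$. So $R_\varepsilon$ is locally uniformly bounded, and dominated convergence gives $R_\varepsilon(x)\to\frac12\Theta(x,x)$.

Also, $b_\varepsilon/\varepsilon$ is bounded by $\pi^{-1}(x-y)^{-2}$ and converges to it. The form of $A$ is
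$$\mathcal E[u]=\frac1{2\pi}\iint\frac{|u(x)-u(y)|^2}{(x-y)^2}dx\,dy+\frac12\int\Theta(x,x)|u|^2dx .$$
We have the following three properties as $\varepsilon\to0$.

1. $\mathcal E_\varepsilon[u]\to\mathcal E[u]$ on the form core $C_c^\infty$, by dominated convergence.
2. If $u_\varepsilon\to u$ in $L^2$, then $\mathcal E[u]\le\liminf\mathcal E_\varepsilon[u_\varepsilon]$, by Fatou's lemma.
3. A sequence with $\varepsilon\to0$, $\|u_\varepsilon\|=1$ and $\mathcal E_\varepsilon[u_\varepsilon]\le C$ is precompact in $L^2$.

To prove the third, note that $\Theta(x,y)\ge c|x|^\gamma$ gives
$$R_\varepsilon(x)\ge\varepsilon^{-1}\big(1-(1+c\varepsilon|x|^\gamma)^{-1/2}\big).$$
So $\limsup\int_{|x|>r}|u_\varepsilon|^2\le Cr^{-\gamma}$.

Next fix $\zeta\in C_c^\infty$ and let $m_\varepsilon(t)=\varepsilon/(\pi(\varepsilon^2+t^2))$. Then
$$\int\frac{1-e^{-\varepsilon|\xi|}}\varepsilon|\widehat{\zeta u_\varepsilon}|^2d\xi=\frac1{2\varepsilon}\iint m_\varepsilon(x-y)\,|(\zeta u_\varepsilon)(x)-(\zeta u_\varepsilon)(y)|^2dx\,dy\le C_\zeta .$$
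Indeed, $m_\varepsilon(x-y)\le2b_\varepsilon(x,y)$ for $x\in\operatorname{supp}\zeta$, $|x-y|\le1$ and small $\varepsilon$. The remaining terms are bounded using $m_\varepsilon(t)/\varepsilon\le1/(\pi t^2)$ and the Lipschitz bound for $\zeta$. Hence $\limsup\int_{|\xi|>r}|\widehat{\zeta u_\varepsilon}|^2\le C_\zeta/r$. The two tail bounds give precompactness.

Let $\nu_j(\varepsilon)=(1-\mu_j(\beta))/\varepsilon$. Property 1 and the min–max principle show that $\mu_j(\beta)$ exists for small $\beta$, and that $\limsup\nu_j\le\lambda_j(A)$.

By property 3, along any sequence $\varepsilon\to0$ the first $j$ eigenfunctions have a subsequence converging to orthonormal functions $\varphi_1,\dots,\varphi_j$. By property 2, $\mathcal E[u]\le\liminf\nu_j$ for unit vectors $u$ in their span. So $\lambda_j(A)\le\liminf\nu_j$, which proves (a).

Since $\mathcal E[\varphi_i]\le\lambda_i(A)$ for each $i$, induction also shows that $A\varphi_i=\lambda_i(A)\varphi_i$.

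**(b)** For $\gamma\ge1$ the potential $\frac12\Theta(x,x)=c_+x_+^\gamma+c_-x_-^\gamma$ is admissible. By Theorem 1 the $\lambda_j(A)$ are distinct, so (a) gives simplicity for small $\beta$.

If $\Theta$ is even, each corresponding eigenfunction of $B_\varepsilon$ is even or odd. Up to a phase it converges to $\varphi_j$, whose parity is $(-1)^{j-1}$ by Theorem 3. This gives the interlacing.

**(c)** The kernel is $1/(\pi P)$ with $P=1+(x-y)^2+\beta^2(x^2+y^2)^2$.

Let $\beta\le1$, and put $p_\pm(x)=\beta x^2\pm\sqrt\beta\,x+\frac12>0$. Expanding gives
$$P=\big(p_+(x)+p_+(y)\big)\big(p_-(x)+p_-(y)\big)+(1-\beta)(x-y)^2 .$$
Put $\psi_{s,t}(x)=\exp\big(-p_+(x)s^2-p_-(x)t^2+2i\sqrt{1-\beta}\,xst\big)$. Gaussian integration gives
$$\pi P(x,y)^{-1/2}=\iint\psi_{s,t}(x)\overline{\psi_{s,t}(y)}\,ds\,dt .$$
So $P^{-1/2}$ is a positive semidefinite kernel. By Schur's product theorem, so is its square. Hence $K_\beta\ge0$.

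Now let $\beta>1$ and suppose $K_\beta\ge0$. Testing on approximations to derivatives of $\delta_0$ shows that the matrix $\big(\partial_x^m\partial_y^nP^{-1}(0,0)\big)_{m,n\ge0}$ is positive semidefinite. Put
$$k(s,t)=\frac1{P(is,-it)}=\frac1{\tilde P(s,t)},\qquad\tilde P=1-(s+t)^2+\beta^2(s^2+t^2)^2 .$$
With $\rho=s^2+t^2$ we have $\tilde P\ge1-2\rho+\beta^2\rho^2>0$. So $k$ is real analytic on $\mathbb R^2$.

Let $Z$ be the set of $s\in\mathbb R$ at which $\big(\partial_1^m\partial_2^nk(s,s)\big)_{m,n}$ is positive semidefinite. It is closed. It contains $0$, because the substitution conjugates the previous matrix by $\operatorname{diag}(i^m)$. It is also open, because near a point of $Z$ the Taylor series shows that $k$ is a positive semidefinite kernel. Thus $Z=\mathbb R$.

But at $s=t=1/(\sqrt2\beta)$ we have $\nabla\tilde P=0$ and $\partial_1\partial_2\tilde P=2$. The diagonal entry $\partial_1\partial_2k=-2/\tilde P^2$ is negative there, a contradiction. Since $K_\beta$ is compact and self-adjoint, it has a negative eigenvalue. ∎

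## 7. Scope of the results

The choice of quantization matters. The operator $(N-1)(N-3)$ has the convex *Wick* symbol $|z|^4$, yet its lowest eigenvalue is double.

I have not settled the following points:

* whether Theorems 1 and 2 hold for the Weyl quantization of every convex symbol;
* simplicity for $|D|^\alpha+V$ with $\alpha<1$, where the symbol is not convex;
* whether the number of zeros in Theorem 3 is always exactly $n-1$;
* the ordering of even and odd eigenvalues of $K_\beta$ outside the regime of Theorem 4(b).
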